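\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
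\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fr}{\mathfrak}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}

\title{Hecke modules of spherical pairs over close local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H<G$ be a spherical pair of reductive groups over $\Z$, with $G$ split, and let $d$ be the number of components of the generic stabilizer of a Borel subgroup acting on $G/H$. We prove that Kazhdan's isomorphism of Hecke algebras, between a local field of characteristic $p$ and the fields close to it, extends to the modules of functions on $G/H$ if and only if $p\nmid d$. This replaces the uniformity hypothesis of Aizenbud, Avni and Gourevitch by a necessary and sufficient condition. We also prove their finite multiplicity conjecture for all spherical pairs over $p$-adic fields, with no wavefront assumption. As an application we obtain two multiplicity one theorems in characteristic $2$.
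\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Two local fields $F,E$ are \emph{$n$-close} if their rings of integers become isomorphic modulo the $n$-th powers of the maximal ideals. A field of positive characteristic is $n$-close to some field of characteristic zero for every $n$. Kazhdan \cite{Kaz} proved that the level $\ell$ Hecke algebras $\cH_\ell(F)$ and $\cH_\ell(E)$ of a split reductive group $G$ are isomorphic when $F$ and $E$ are close enough; see \cite{Ga} for non-split groups.

Aizenbud, Avni and Gourevitch \cite{AAG} studied the $\cH_\ell(F)$-modules
$$\cM_\ell(F):=\Sc(G(F)/H(F))^{K_\ell(F)},$$
where $H<G$ and $K_\ell(F)$ is the $\ell$-th congruence subgroup. They proved two theorems. These modules are finitely generated, provided that multiplicities are finite. They agree over close fields, provided that the pair is \emph{uniform spherical}, a list of conditions on a relative Cartan decomposition which they verified for two families of pairs. We remove both provisos.

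As in \cite{AAG}, call $(G,H)$ \emph{$F$-spherical} if $P(F)\bs G(F)/H(F)$ is finite for every parabolic subgroup $P$. Our first result is the characteristic zero case of the conjecture in \cite[\S 2.3]{AAG}.

\begin{introthm}\label{thm:A}
Let $F$ be a non-Archimedean local field of characteristic $0$, let $G$ be a reductive group over $F$, and let $H<G$ be an algebraic subgroup such that $(G,H)$ is $F$-spherical. Then
$$\dim\Hom_{H(F)}(\rho,\delta)<\infty$$
for every irreducible smooth representation $\rho$ of $G(F)$ and every positive character $\delta$ of $H(F)$. Moreover, $\Sc(G(F)/H(F))^K$ is finitely generated over the Hecke algebra of $(G(F),K)$ for every compact open subgroup $K$.
\end{introthm}

Finiteness was known for symmetric pairs, by Delorme \cite{Del}, and for wavefront spherical varieties of split groups, by Sakellaridis and Venkatesh \cite{SV}. Dagan \cite{Da} recently gave uniform bounds for symmetric pairs. The new ingredient here is a vanishing theorem for periods of cuspidal representations, which we prove globally.

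To state the main result, let $H<G$ be reductive groups over $\Z$, with $G$ split, and suppose that a Borel subgroup $B$ has an open orbit on $(G/H)_\C$. Let $d=d(G,H)$ be the number of connected components of the stabilizer in $B(\C)$ of a point of this orbit.

\begin{introthm}\label{thm:B}
For a local field $F$ of characteristic $p>0$ the following are equivalent.
\begin{enumerate}
\item $p\nmid d$.
\item The pair $(G,H)$ is $F$-spherical.
\item For every $\ell\geq1$, the $\cH_\ell(F)$-module $\cM_\ell(F)$ is finitely generated.
\item For every $\ell\ge1$ there is $n$ such that $\cM_\ell(F)\cong\cM_\ell(E)$, compatibly with Kazhdan's isomorphism, for all $E$ that are $n$-close to $F$.
\end{enumerate}
Moreover, there is a constant $c$, depending only on $(G,H)$, such that $\cM_\ell(F)\cong\cM_\ell(E)$ for all $\ell\geq 1$ and all $(\ell+c)$-close local fields $F,E$ whose residue characteristic does not divide $d$.
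\end{introthm}

A uniform spherical pair over $\Z$ satisfies (4) for all $F$, so it has $d=1$. Thus Theorem \ref{thm:B} contains \cite[Theorem B]{AAG}. For symmetric pairs $d$ is a power of $2$, so all of them are covered in odd characteristic. On the other hand, $d=2$ for the diagonal torus of $\SL_2$, so some restriction on $p$ is unavoidable.

\begin{introcor}\label{cor:C}
Suppose that $p\nmid d$. Then $\dim\Hom_{H(F)}(\rho,\C)$ is finite for every local field $F$ of characteristic $p$ and every irreducible smooth $\rho$. Any bound on these dimensions that is valid over all finite extensions of $\Q_p$ is also valid over $F$. In particular, the Gelfand property passes to characteristic $p$.
\end{introcor}

\begin{introthm}\label{thm:D}
Over every non-Archimedean local field, $(\GL_{n+k},\GL_n\times\GL_k)$ is a Gelfand pair, and the pair of split groups $(\SO_{n+1},\SO_n)$ is a strong Gelfand pair.
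\end{introthm}

These statements are due to \cite{JR} and \cite{Wa} in characteristic $0$, and to \cite{AAG} and \cite{Me} in odd characteristic. The new case is characteristic $2$.

\begin{rem}
We do not know whether one can take $c=0$. In positive characteristic we prove finiteness of multiplicities only for the pairs of Theorem \ref{thm:B}. We also do not treat the more general base rings allowed in \cite[\S3]{AAG}.
\end{rem}

\subsection{Structure of the paper}
Section \ref{sec:prel} fixes notation.

Section \ref{sec:fin} contains the proof of Theorem \ref{thm:A}. The vanishing theorem is in Subsection \ref{ss:van}. In Subsection \ref{ss:lim} we show that it applies to limits of conjugates of $H$, and in Subsection \ref{ss:pfA} we conclude.

Section \ref{sec:close} contains the proof of Theorem \ref{thm:B}. In Subsection \ref{ss:jets} we compare Hecke modules by means of a compactification. We construct the compactification in Subsections \ref{ss:cell} and \ref{ss:poly}, and prove the converse implications in Subsection \ref{ss:pfB}.

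Corollary \ref{cor:C} and Theorem \ref{thm:D} are derived in Section \ref{sec:app}.

\section{Preliminaries and notation}\label{sec:prel}

Local fields are non-Archimedean and representations are smooth and complex. Reductive groups have connected fibres. Gothic letters denote Lie algebras, a subscript $x$ denotes the stabilizer of $x$, and $\Sc$ denotes locally constant compactly supported functions.

\subsection{Hecke algebras}
For $n$-close fields we fix an isomorphism $O_F/\pi^n\cong O_E/\pi^n$ and uniformizers, both denoted $\pi$, that correspond under it. Let $G$ be split over $\Z$, with Borel subgroup $B=TU$. Put $K_0=G(O_F)$ and let $\ell\ge1$. For a dominant coweight $\mu$, let $t_\mu\in\cH_\ell(F)$ be the probability measure on $K_\ell\pi^\mu K_\ell$. Then $t_\mu t_{\mu'}=t_{\mu+\mu'}$. Hence $\cH_\ell(F)$ is generated by $K_0/K_\ell$ and the $t_\mu$ with $\mu$ in a finite set $\Theta$ that depends only on $G$. Kazhdan's isomorphism is the one that matches these generators.

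\subsection{Spherical pairs over $\Z$}\label{ss:Z}
Let $(G,H)$ be as in Theorem \ref{thm:B}. Then $X=G/H$ is a smooth affine $\Z$-scheme \cite[Theorem 9.4.1]{Al}. Let $\Gamma$ be the monoid of characters $\chi$ for which there is $0\neq f_\chi\in\Z[X]$ with $f_\chi(bx)=\chi(b)f_\chi(x)$ for $b\in B$. We take $f_\chi$ primitive, which determines it up to sign.

Choose generators $\chi_1,\dots,\chi_s$ of $\Gamma$, and put
$$\lambda=\textstyle\sum\chi_j,\qquad f=f_\lambda,\qquad X^\circ=\{f\ne0\}.$$
Every $f_\chi$ divides a power of $f$. Let $Q=M_QN\supset B$ be the parabolic subgroup attached to $\lambda$, with Levi subgroup $M_Q\supset T$. Let $\Lambda$ be the group generated by $\Gamma$, let $T_0<T$ be its common kernel, and let $A=T/T_0$.

In characteristic zero, the local structure theorem \cite{BLV} says that $X^\circ$ is the open $B$-orbit, and that the stabilizer in $Q$ of any of its points is $N$-conjugate to the kernel of a homomorphism $M_Q\to A$ extending $T\to A$. In particular, $d$ is the order of the torsion subgroup of $X^*(T)/\Lambda$.

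\section{Finite multiplicity}\label{sec:fin}

Throughout this section $F$ has characteristic $0$.

Here is the plan. After a reduction to cuspidal $\sigma$, we must show that the generalized matrix coefficients of $\sigma$ are compactly supported modulo the center. As in \cite{Del,SV}, it suffices that $\sigma$ have no functional invariant under a limit of conjugates of $H$. In the wavefront case such a limit contains the unipotent radical of a proper parabolic subgroup. In general it does not, and we use a torus that normalizes it instead.

\subsection{A vanishing theorem}\label{ss:van}

Call $\varphi\in\Sc(G(F))$ a \emph{cusp form} if $\int_{U(F)}\varphi(gug')\,du=0$ for all $g,g'$ and for the unipotent radical $U$ of every proper parabolic subgroup.

\begin{prop}\label{prop:van}
Let $G$ be semisimple over $F$. Let $L<G$ be a connected subgroup with no non-trivial characters over $\overline F$, and let $\mu:\Gm\to G$ be a cocharacter that normalizes $L$ and is not contained in $L$. Suppose that the Borel subgroups of $G_{\overline F}$ containing an $L(\overline F)$-conjugate of $\mu$ are dense in the flag variety $\cF$. Then $\int_{L(F)}\varphi(l)\,dl=0$ for every cusp form $\varphi$.
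\end{prop}

The global part of the proof follows the idea of the vanishing periods of \cite{AGR}, and uses Poincar\'e series as in \cite{PSP}. Put $J=L\rtimes\Gm$. It maps to $G$ by $(l,t)\mapsto l\mu(t)$, and we let $\chi:J\to\Gm$ be the projection.

\begin{lem}\label{lem:all}
The character $\chi$ is non-trivial on $J_y^0$ for every $y\in\cF(\overline F)$.
\end{lem}
\begin{proof}
The set $\cB$ of points where this fails misses a dense constructible set, so $\overline\cB\neq\cF$. Let $y\in\cB$, let $\alpha$ be a simple root, and let $C\cong\bP^1$ be the fibre of $\cF\to G/P_\alpha$ through $y$. Let $J'$ be the identity component of the stabilizer of $C$ in $J$. Either $J'y$ is dense in $C$, or $J'$ fixes $y$. In the second case $\chi(J')=1$ and $C\subset\cB$. So in both cases $C\subset\overline\cB$.

The maps $\cF\to G/P_\alpha$ are open, so $\overline\cB$ is a union of fibres of each of them. Hence it is empty.
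\end{proof}

\begin{lem}\label{lem:count}
Suppose that $G$ is split. Let $\rho$ be an irreducible unramified representation of $G(F)$ and $\omega$ a character of $F^\times$. Then $\Hom_{J(F)}(\rho,(\omega|\cdot|^s)\circ\chi)\neq0$ for at most countably many $s\in\C$.
\end{lem}
\begin{proof}
The representation $\rho$ is a quotient of a principal series. So a non-zero element of this space gives an equivariant distribution on $\cF(F)$ with values in a line bundle. By \cite[6.9, 6.15]{BZ}, some $J(F)$-orbit carries a non-zero equivariant distribution. Therefore, for some $y\in\cF(F)$, the restriction of $(\omega|\cdot|^s)\circ\chi$ to $J_y(F)$ equals the inducing character times modulus characters.

By Lemma \ref{lem:all}, $J_y$ has a cocharacter $\eta$ over $F$ with $m=\langle\chi,\eta\rangle\ne0$. Evaluating at $\eta(\pi)$, we find that $(\omega(\pi)|\pi|^s)^m$ lies in a countable group that depends only on $\rho$.
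\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:van}]
Step 1. Reduction to data defined over a number field $k$ with $k_v=F$.

Spread $(G,L,\mu)$ out over a smooth $\Q$-scheme $Y=\Spec R$, with $R\subset F$ finitely generated, so that $L$ is smooth over $Y$ and the hypotheses hold in every fibre. The scheme of isomorphisms between two reductive group schemes is smooth. So for $y\in Y(F)$ near the tautological point we can identify $G_y$ with $G$, continuously in $y$. The integral of $\varphi$ over $L_y(F)$, with respect to a relative invariant volume form, is then continuous in $y$. The points algebraic over $\Q$ are dense in $Y(F)$, and each of them is defined over a number field that is dense in $F$.

Step 2. Cuspidal automorphic forms have zero period over $[L]=L(k)\bs L(\bA)$.

The space $[L]$ has finite volume, and $G/L$ is quasi-affine. Since $\mu$ acts non-trivially on $k[G/L]$, some representation of $G$ contains a rational $L$-fixed vector $e\neq 0$ with $\mu(t)e=t^me$ and $m\neq0$.

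Let $\phi$ be a smooth vector in an irreducible cuspidal automorphic representation $\Pi$. It is rapidly decreasing \cite[I.2]{MW}, so $|\phi(g)|\le C_r\|g^{-1}e\|^r$ for all $r\ge0$, where $\|\cdot\|$ is an adelic height. Thus the function
$$I_\phi(t)=\int_{[L]}\phi(l\mu(t))\,dl$$
on $\bA^\times/k^\times$ is $O(|t|^{-mr})$ for all $r\geq0$.

For a unitary Hecke character $\omega$, the integral $\int I_\phi(t)\omega(t)|t|^s\,d^\times t$ therefore converges absolutely when $m\operatorname{Re}s>0$. As a functional of $\phi$, it transforms under $J(k_w)$ by $(\omega_w|\cdot|^s)^{-1}\circ\chi$ at every finite place $w$. Choose $w$ at which $G$ is split and $\Pi$ is unramified. By Lemma \ref{lem:count} the integral vanishes for all but countably many $s$, and hence for all $s$. Fourier inversion gives $I_\phi=0$.

Step 3. Poincar\'e series.

Take $\varphi^v\in C_c^\infty(G(\bA^v))$ with $\varphi^v\geq0$ and $\varphi^v(1)>0$. Put $\varphi'=\varphi\otimes\varphi^v$ and $\phi(g)=\sum_{\gamma\in G(k)}\varphi'(\gamma g)$. This function is cuspidal and compactly supported modulo $G(k)$.

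For $\alpha\in C_c^\infty(G(\bA))$, convolution with $\alpha$ is bounded from $L^2_{\rm cusp}$ to $L^\infty$. So $\psi\mapsto\int_{[L]}\psi*\alpha$ is continuous on $L^2_{\rm cusp}$, and it vanishes by Step 2. Letting $\alpha$ approximate the identity, we get
$$0=\int_{[L]}\phi=\sum_{\gamma\in G(k)/L(k)}\int_{L(\bA)}\varphi'(\gamma l)\,dl .$$
As $L$ is the stabilizer of a rational vector in a representation, only finitely many cosets contribute. Shrinking the support of $\varphi^v$ at an Archimedean place leaves only the trivial coset. Its term is a positive multiple of $\int_{L(F)}\varphi$.
\end{proof}

\begin{cor}\label{cor:van}
Let $G$ be reductive and let $L,\mu$ satisfy the hypotheses of Proposition \ref{prop:van} in the derived group $G'$. Then every irreducible cuspidal representation $\sigma$ of $G(F)$ has zero $L(F)$-coinvariants.
\end{cor}
\begin{proof}
Let $G^1<G(F)$ be the common kernel of the unramified characters. Then $\sigma|_{G^1}$ is a sum of irreducible compact representations. For $v$ in one summand, Schur orthogonality gives a matrix coefficient $\varphi\in\Sc(G^1)$ with $\sigma(\varphi)v=v$. The right translates of $\varphi$ restrict to cusp forms on $G'(F)$. So for an $L(F)$-invariant functional $\theta$,
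$$\theta(v)=\int_{L(F)\bs G^1}\Big(\int_{L(F)}\varphi(lg)\,dl\Big)\theta(gv)\,dg=0.\qedhere$$
\end{proof}

\subsection{Limits of stabilizers}\label{ss:lim}

Let $G$ be reductive, with derived group $G'$ and maximal split central torus $Z$. Let $P=MU$ be a minimal parabolic subgroup and $S<M$ the maximal split torus. In this subsection $X=G/H$ is quasi-affine and has an open $P$-orbit $X^\circ$. We write $H_x$ for the stabilizer of $x$ in $G$.

Choose a projective closure of $G$ to which conjugation extends. Let $\cY$ be the closure, in its Hilbert scheme, of the set of closures of the groups $H_x$. The universal family meets $G\times\cY$ in a flat subgroup scheme, which is smooth by Cartier's theorem. Consequently, if $H_{x_n}\to L$ in the compact space $\cY(F)$, then $L$ is an algebraic subgroup, $\fr h_{x_n}\to\fr l$, and every element of $L(F)$ is a limit of elements of the groups $H_{x_n}(F)$.

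The next lemma is a variant of the polar decomposition of \cite{KK}, and is proved by the same method.

\begin{lem}\label{lem:lim}
Suppose that no subsequence of $x_n\in X(F)$ is bounded modulo $Z(F)$. Then a subsequence of $H_{x_n}$ converges to a group $L$ with the following properties, after conjugating $L$ by an element of $G(F)$. We have $\fr l+\fr p=\fr g$, and there is a cocharacter $\mu$ of $S\cap G'$ that normalizes $L$ and is not contained in $L$.
\end{lem}
\begin{proof}
Step 1. A slice.

Choose non-zero finite-dimensional $M$-stable subspaces $W_1,\dots,W_r\subset F[X]^U$ that generate the field $F(X)^U$, such that $S$ acts on each $W_i^*$ by a character $\lambda_i$. Let $f_i:X\to W_i^*$ be the evaluation maps. By Rosenlicht's theorem and homogeneity, the fibres of $(f_i)$ in $X^\circ$ are the $U$-orbits.

Rational vectors have closed orbits under anisotropic reductive groups \cite{Ke}. Hence, for each $i$, some $M$-semi-invariant form of positive degree in $f_i$ is non-zero on $X^\circ$. Let $f_0$ be the product of these forms. Its character $\lambda_0$ restricts on $S$ to a positive combination of the $\lambda_i$.

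Let $Q=M_QN$, with $M_Q\supset M$, be the stabilizer of the line $Ff_0$. Let $D<M_Q$ be generated by the relative root groups of $M_Q$. All $\lambda_i$ are antidominant, so they all vanish on the relative coroots of $M_Q$. Thus $D$ acts trivially on every $W_i$. For $x\in X^\circ$ the orbit $Ux$ is closed in $X$ and open in a fibre of $(f_i)$, so it is $D$-stable.

Let $\xi(x)\in\fr g^*$ be the logarithmic derivative at $1$ of $g\mapsto f_0(gx)$. The map $\xi$ is $Q$-equivariant, and its values extend $d\lambda_0|_{\fr q}$. The group $N$ acts simply transitively on the set of such extensions. Let $\xi_0$ be the $M_Q$-invariant one.

If $z\in X^\circ$ and $\xi(z)=\xi_0$, then $(U\cap M_Q)z=Uz\cap\xi^{-1}(\xi_0)$. This is an affine $D$-variety on which a unipotent subgroup of $D$ acts transitively, so it is a point. Hence
\begin{equation}\label{eq:stab}
\fr u\cap\fr m_Q\subset\fr p_z\subset\fr m_Q .
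\end{equation}

Step 2. Normalizing the sequence.

We may pass to subsequences, and multiply $x_n$ by central elements or by a convergent sequence in $G(F)$. The functions $g\mapsto f_i(gx_n)$, $0\le i\le r$, lie in fixed finite-dimensional spaces. So we may assume that, after rescaling, they converge to functions $\phi_i\neq0$. Translating by a generic element, we may assume that $\phi_i(1)\ne0$ for all $i$ and that $x_n\in X^\circ$.

Then $\xi(x_n)$ converges, so a convergent sequence in $N(F)$ brings us to the case $\xi(x_n)=\xi_0$. There are finitely many $P(F)$-orbits in $X^\circ(F)$. By Step 1 we may therefore assume that $x_n\in M(F)z$ for a fixed $z$ with $\xi(z)=\xi_0$. Let $S'=(S\cap G')^0$. As $M(F)/S'(F)Z(F)$ is compact, we may assume that $x_n=s_nz$ with $s_n\in S'(F)$, and that $H_{x_n}\to L$.

Now $\phi_i(1)$ is a non-zero multiple of $f_i(z)$, and the logarithmic derivative of $\phi_0$ at $1$ is $\xi_0$.

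Step 3. Conclusion.

Every $\phi_i$ is right $L$-invariant. Hence $\fr l\cap\fr p$ kills all $f_i(z)$, so it lies in $\fr p_z+\fr u$. It also kills $\xi_0$, so it lies in $\fr m_Q$. By \eqref{eq:stab}, $\fr l\cap\fr p\subset\fr p_z$. Since $\dim L=\dim H$, it follows that $\fr l+\fr p=\fr g$.

Let $\overline{S}$ be a toric compactification of $S'z$. A subsequence of $(H_{x_n},x_n)$ converges in $\cY\times\overline S$. The limit lies in the boundary of the $S'$-orbit of $(H_z,z)$, because $x_n$ is unbounded. So its stabilizer in $S'$ has larger dimension than $S'_z$. Take a cocharacter $\mu$ of this stabilizer that is not contained in $S'_z$. It normalizes $L$, and $d\mu\notin\fr l$ because $\fr l\cap\fr p\subset\fr p_z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{ss:pfA}

Step 1. The case of a cuspidal representation $\sigma$.

Write $H$ as the stabilizer of a line, on which it acts by a character $\omega$. Replacing $G$ by $G\times\Gm$, $H$ by the graph of $\omega$ and $\sigma$ by $\sigma\boxtimes1$, we may assume that $X=G/H$ is quasi-affine. It has an open $P$-orbit, since $G(F)$ is Zariski dense in $G$.

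Fix $0\neq v\in\sigma$. Let $\Omega\subset G(F)/H(F)$ be the set of cosets $gH(F)$ such that $\theta(g^{-1}v)\ne0$ for some $\theta\in\Hom_{H(F)}(\sigma,\delta)$. We claim that $\Omega$ is bounded modulo $Z(F)$. The claim suffices: $\theta$ is determined by the function $g\mapsto\theta(g^{-1}v)$, and this function is then determined by finitely many values.

Suppose that the claim fails. Then Lemma \ref{lem:lim} gives points $x_n$ with $H_{x_n}\to L$, and functionals $\theta_n$ with $\theta_n(v)\ne0$ that transform under $H_{x_n}(F)$ by positive characters. It also gives $\mu$, and a conjugate of $P$ that we again call $P$.

Let $L_1<L$ be generated by the two unipotent subgroups whose Lie algebras are the positive and the negative part of $\fr l$ with respect to $\mu$. It lies in $G'$, has no non-trivial characters, and is normalized by $\mu$. Since $\fr l+\fr p=\fr g$, the set $L_1Z_G(\mu)P$ is dense in $G$. For $g=lzp$ in this set, the radical of $gPg^{-1}$ contains $l\mu l^{-1}$, and hence so does every Borel subgroup of $gPg^{-1}$. So Corollary \ref{cor:van} applies to $L_1$.

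The group $L_1(F)$ is generated by its compact elements. Therefore $v=\sum_j(l_j-1)w_j$, with $w_j\in\sigma$ and $l_j\in L_1(F)$ compact. For large $n$ there are compact elements $h_j\in H_{x_n}(F)$ so close to $l_j$ that $h_jw_j=l_jw_j$. Positive characters are trivial on compact elements, so $\theta_n(v)=0$. This is a contradiction.

Step 2. The general case.

Write $\rho$ as a quotient of a representation parabolically induced from an irreducible cuspidal one. Filter the induced representation by the finitely many $H(F)$-orbits on the partial flag variety. By Frobenius reciprocity, the orbit of a parabolic subgroup $P'$ contributes at most $\dim\Hom_{(H\cap P')(F)}(\sigma',\delta')$. Here $\sigma'$ is an irreducible cuspidal representation of the Levi quotient $M'$, and $\delta'$ is a positive character.

Let $H'$ be the image of $H\cap P'$ in $M'$. The map $(H\cap P')(F)\to H'(F)$ is onto, and its kernel is unipotent, so $\delta'$ descends to $H'(F)$. The pair $(M',H')$ is $F$-spherical. By Step 1 each contribution is finite.

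Finally, \cite[Theorem A]{AAG} states that for an $F$-spherical pair, finiteness of all the spaces $\Hom_{H(F)}(\rho,\C)$ implies the finite generation that we assert. \qed

\section{Hecke modules over close local fields}\label{sec:close}

We return to the notation of Subsection \ref{ss:Z}.

Instead of a Cartan decomposition we use a compactification of $X$, in which $K_\ell$-orbits become points over $O_F/\pi^\ell$. The main work is to construct it over $\Z_p$ when $p\nmid d$. For this we attach to $X$ a polyhedron, which interpolates between the valuation cones in characteristics $p$ and $0$, and prove that it is a cone.

\subsection{Comparison of Hecke modules}\label{ss:jets}

The following is a relative form of a notion studied in \cite{Br} and, in positive characteristic, in \cite{Hu}.

\begin{defn}
Let $R$ be $\Z_p$ or a localization of $\Z$. A \emph{log homogeneous compactification} of $X_R$ is a smooth projective $R$-scheme $\overline X\supset X_R$ with a compatible $G$-action and a $G$-linearized ample line bundle, such that
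\begin{enumerate}
\item $\overline X\setminus X_R$ is a relative simple normal crossing divisor $D$ with $G$-stable components $D_1,\dots,D_r$;
\item the map $\fr g\otimes\cO_{\overline X}\to T_{\overline X/R}(-\log D)$ is onto.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:jets}
Suppose that such a compactification exists. Then there is $c$ with the following property. Let $\ell\ge1$, and let $F,E$ be $(\ell+c)$-close fields whose rings of integers are $R$-algebras. Then there is a bijection
$$K_\ell(F)\bs G(F)/H(F)\to K_\ell(E)\bs G(E)/H(E)$$
that preserves the base point, such that the induced map $\cM_\ell(F)\to\cM_\ell(E)$ commutes with $K_0/K_\ell$ and with $t_\mu$ for $\mu\in\Theta$.
\end{prop}
\begin{proof}
Step 1. Description of the orbits.

Choose a linearized very ample line bundle $\cL_0$ such that all $\cL_i=\cL_0(D_i)$ are very ample. We get an equivariant embedding $\overline X\subset\prod_{i=0}^r\bP(V_i)$. Let $\widehat X\subset\prod(V_i\setminus0)$ be the preimage of $\overline X$.

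The canonical section of $\cO(D_i)$ defines a $G$-invariant function $e_i$ on $\widehat X$, of degree $1$ in $v_i$ and $-1$ in $v_0$. Locally $e_i$ is a torus coordinate times an equation of $D_i$. So (1) says that $e=(e_i):\widehat X\to\bA^r$ is smooth. Condition (2) says that $G\times\Gm$, with $\Gm$ acting by diagonal scaling, acts with surjective differential on the fibres of $e$.

For a quotient $O$ of $O_F$ put
$$\cX(O)=\{(a,v)\in\Z_{\ge0}^r\times\widehat X(O):e_i(v)=\pi^{a_i}\text{ for all }i\}/O^\times .$$
Since $\overline X$ is proper, $X(F)=\cX(O_F)$. Apply Hensel's lemma to the smooth $O_F$-schemes $e^{-1}(\pi^a)$ and to their smooth orbit maps. It gives
$$K_m(F)\bs X(F)=\cX(O_F/\pi^m)\qquad(m\ge1).$$
For $m$-close fields we thus get a $K_0/K_m$-equivariant bijection between the sets of $K_m$-orbits.

Step 2. Hecke operators.

Choose $c$ such that the weights of every $\mu\in\Theta$ on every $V_i$ lie in $[-c/2,c/2]$. Let $x=(a,v)\in X(F)$. Write $\pi^{-\mu}v_i=\pi^{b_i}w_i$ with $w_i$ primitive. Then $|b_i|\le c/2$, and
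$$\pi^{-\mu}x=\big((a_i-b_i+b_0)_i,\,w\big).$$
In a weight basis, each coordinate of $w_i$ is the corresponding coordinate of $v_i$ times $\pi^j$ with $j\ge-c$. Hence the $b_i$, and $w$ modulo $\pi^\ell$, are computed from $v$ modulo $\pi^{\ell+c}$ by the same rule for $F$ and for $E$.

For a $K_\ell$-invariant function $\varphi$, the value $(t_\mu\varphi)(x)$ is the average of $\varphi(\pi^{-\mu}kx)$ over $k\in K_\ell/K_{\ell+c}$. So the bijection commutes with $t_\mu$.

Finally, the $K_\ell$-orbits in $G(F)/H(F)\subset X(F)$ are exactly those that can be reached from the base point by Hecke operators. So these orbits are matched as well.
\end{proof}

\subsection{The open cell}\label{ss:cell}

Fix any prime $p$. Put $\K=\overline\Q_p$, with valuation ring $\cO$ and residue field $\kappa$.

Reductive group schemes are power reductive \cite{Se,FvdK}: under an equivariant surjection of algebras, every invariant has a power that lifts to an invariant. Following \cite{KR}, apply this to the action of $H$ on $\Z_p[G]^U\to\F_p[G]^U$. It shows that every $B$-semi-invariant in $\F_p[X]$ has a power proportional to some $f_\chi$. Hence $X_\kappa$ is spherical, with open orbit $X^\circ_\kappa$. By Lang's theorem and smoothness, $X^\circ(\Z_p)\neq\emptyset$.

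For $\chi\in\Gamma$ let $V_\chi$ be the module of functions $v$ on $G$ with $v(bg)=\chi(b)v(g)$, on which $G$ acts by right translation. Its lowest weight is $\chi$. Define
$$\phi_\chi:X\to V_\chi,\qquad \phi_\chi(x)(g)=f_\chi(gx).$$
Let $\cA\subset\bP(V_\lambda)$ be the affine space $\{v(1)\ne0\}$ over $\Z_p$. It is $Q$-stable, its translates cover $\bP(V_\lambda)$, and its preimage in $X$ is $X^\circ$. We use $\phi_\lambda$ to pull functions on $\cA$ back to $X^\circ$.

\begin{lem}\label{lem:gauss}
The coordinates of $\phi_\chi/f_\chi$ are integral over $\Z_p[\cA]$.
\end{lem}
\begin{proof}
For suitable $\chi'\in\Gamma$ and $m$ we have $(\phi_\chi/f_\chi)(\phi_{\chi'}/f_{\chi'})=(\phi_\lambda/f)^m$, as functions on $G$ with coefficients in $\Q_p(X)$. Take any valuation ring of $\Q_p(X)$ containing $\Z_p[\cA]$. The Gauss norm on functions on $G$ is multiplicative, and the right side has norm $1$. Each factor on the left takes the value $1$ at the identity, so it has norm at least $1$. Hence both factors have norm $1$.
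\end{proof}

The next lemma is an integral version of \cite[Satz 1.2]{Kn1}.

\begin{lem}\label{lem:finite}
\begin{enumerate}
\item The map $N\times\cA\to\cA\times\cA$, $(n,v)\mapsto(nv,v)$, is finite.
\item There is a closed $T$-stable subscheme $Z\subset\cA$ such that $N\times Z\to\cA$ is finite and onto.
\end{enumerate}
\end{lem}
\begin{proof}
A regular dominant cocharacter contracts $N$ to $1$, and contracts $\cA$ to the lowest weight line $v_0$. By the graded Nakayama lemma, either map is finite as soon as the preimage of the origin is finite over $\kappa$. The stabilizer of $v_0$ in $N(\kappa)$ is trivial. This proves (1).

It also shows that $n\mapsto nv_0$ is finite and injective modulo $p$. So for each root coordinate $u_\beta$ on $N$ there is a $T$-homogeneous $h_\beta\in\Z_p[\cA]$ such that $h_\beta(nv_0)$ is congruent modulo $p$ to a power of $u_\beta(n)$. Let $Z$ be defined by the $h_\beta$. Then $Z_\kappa$ meets $Nv_0$ only in $v_0$, so $N\times Z\to\cA$ is finite. It is onto because $\dim Z\ge\dim\cA-\dim N_\kappa$.
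\end{proof}

\subsection{The polyhedron and the compactification}\label{ss:poly}

In this subsection $p\nmid d$. Put $\fr a=\Hom(\Lambda,\Q)$, so that we have $\val:A(\K)\to\fr a$. For a polyhedron $\cP\subset\fr a$, let $\cR(\cP)\subset\K[A]$ be the $\cO$-algebra spanned by the monomials $b\chi$ with $\val b+\chi\ge0$ on $\cP$. We use the same notation with $T$ in place of $A$.

\begin{lem}\label{lem:poly}
There are a $T_0$-fixed point $x_1\in X^\circ(\cO)$ and a rational polyhedron $\cP\ni0$ with the following property. Under the isomorphism $N\times A\to X^\circ_\K$, $(n,a)\mapsto nax_1$, the integral closure of $\cO[\cA]$ in $\K[X^\circ]$ is $\cO[N]\otimes\cR(\cP)$.

The polyhedron has non-empty interior, and its inner normals are non-negative combinations of simple roots. The same map identifies $N\times A$ with $X^\circ$ over $\cO$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:finite}(2) there is $x\in X^\circ(\K)$ whose image in $\cA$ lies in $Z$. The non-zero coordinates in $\cA$ of the image of $tx$ are monomials $b_i\tau_i(t)$, where each $\tau_i\neq0$ is a sum of positive roots. Let $\widetilde\cP\subset X_*(T)_\Q$ be defined by $\val b_i+\tau_i\ge0$. It has non-empty interior.

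Pull functions back along $(n,t)\mapsto ntx$. By Lemma \ref{lem:finite}(2), $\cO[N]\otimes\cO[b_i\tau_i]$ is finite over $\cO[\cA]$. By Farkas' lemma, the integral closure of $\cO[\cA]$ in $\K[N\times T]$ is therefore $\cO[N]\otimes\cR(\widetilde\cP)$. In particular, $ntx$ maps to $\cA(\cO)$ if and only if $n\in N(\cO)$ and $\val t\in\widetilde\cP$.

Consider the group
$$N_\flat=\{n\in N(\K):tnt^{-1}\in N(\cO)\text{ whenever }\val t\in\widetilde\cP\}.$$
Replacing $x$ by a point of $N_\flat x$ does not change the description of the integral closure.

For $s\in T_0(\cO)$ there is a unique $n_s\in N(\K)$ with $sx=n_sx$. If $\val t\in\widetilde\cP$, then $tsx=(tn_st^{-1})tx$ maps to $\cA(\cO)$. Hence $n_s\in N_\flat$, and $s\mapsto n_s^{-1}$ is a cocycle.

Since $p\nmid d$, there is a finite subgroup $\Delta<T_0(\cO)$ of order prime to $p$ with $N^\Delta=N^{T_0}$. The filtration of $N_\flat$ by heights of roots has $\cO$-modules as quotients, so $H^1(\Delta,N_\flat)$ is trivial. Thus some $x_1\in N_\flat x$ is fixed by $\Delta$. The orbit $Nx$ is free and contains a $T_0$-fixed point, so $x_1$ is fixed by $T_0$. The integral closure has the stated form, with $\cP$ the image of $\widetilde\cP$.

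Move $x_1$ by $T(\K)$ so that all $f_\chi(x_1)$ are units. Points of $X^\circ(\cO)$ map to $\cA(\cO)$, and all $f_\chi$ are units on them. So $0\in\cP$ and $X^\circ(\cO)\subset N(\cO)A(\cO)x_1$. Equality holds because the right side is a single $N(\cO)T(\cO)$-orbit. Finally, a smooth affine $\cO$-scheme is determined by its generic fibre and its $\cO$-points.
\end{proof}

We identify a $G$-invariant valuation $\nu$ with the functional $\chi\mapsto\nu(f_\chi)$. With this convention, the spherical roots are the inner normals of the valuation cone. Fix a Weyl-invariant scalar product on $X^*(T)_\Q$. Recall that a simple root $\alpha$ has \emph{type $(2a)$} if the generic stabilizer in $P_\alpha$ acts on $P_\alpha/B$ through the normalizer of a torus of $\operatorname{PGL}_2$. The generic stabilizer in $B$ then has a quotient of order $2$.

\begin{thm}[Knop]\label{thm:knop}
Suppose that a spherical variety over $\kappa$ has exactly two spherical roots $\sigma,\tau$, and that $(\sigma,\tau)>0$. Then $p=2$, and some simple root has type $(2a)$.
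\end{thm}

Indeed, by \cite[Theorem 4.5]{Kn2} we have $p=2$, and one of the two roots, say $\sigma$, is simple. So it has type $(a)$ or $(2a)$. In type $(a)$, one of the two colors moved by $\sigma$ is positive on $\tau$, by \cite[Proposition 2.3]{Kn3}. Then $\tau$ is simple by \cite[Proposition 6.5]{Kn3}, which contradicts $(\sigma,\tau)>0$.

Let $\cC$ be the recession cone of $\cP$.

\begin{lem}\label{lem:Xz}
For every $z\in\cP$ there is a spherical $G_\kappa$-variety $X_z$ with weight lattice $\Lambda$ whose valuation cone is the tangent cone of $\cP$ at $z$. Its generic stabilizer in $B$ has $d$ components. Moreover, the valuation cone of $X_\K$ is contained in $\cC$.
\end{lem}
\begin{proof}
Use as base point $x=ax_1$ with $\val a=z$, and translate $\cP$ so that $z=0$. The function $g\mapsto f(gx)/f(x)$ lies in $\cO[G]$. Let $G^\circ\subset G_\cO$ be the open set where it is invertible.

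For $g\in G^\circ(\cO)$, the point $gx$ maps to $\cA(\cO)$, and all $f_\chi(gx)/f_\chi(x)$ are units by Lemma \ref{lem:gauss}. So $gx\in N(\cO)A(\cO)x$. Therefore $g\mapsto gx$ extends to a morphism $G^\circ\to N\times A$ over $\cO$, which is the projection on $NT$.

It follows that the Gauss valuation of $\K(G)$ restricts on $\K(X)$ to the Gauss valuation of $N\times A$. The former is $G(\cO)$-invariant, so the subfield $\kappa(N\times A)\subset\kappa(G)$ is stable under left translations. It is thus the function field of a homogeneous variety $X_z$, which is spherical.

The $B$-semi-invariants of this field are the multiples of the characters of $A$, that is, of the reductions $\bar f_\chi$. The generic fibres of the map to $A$ are free $N$-orbits. So a generic stabilizer in $B$ maps bijectively onto the kernel of $B/N\to A$, which has $d$ components.

Let $\nu$ be an invariant valuation of $X_z$. The coordinates of $\cA$ reduce to linear combinations of the functions $(g\bar f)/\bar f$, so $\nu\geq0$ on them. If $\chi\ge0$ on $\cP$, then $\chi$ is integral over these coordinates, and hence $\nu(\chi)\ge0$. So $\nu$ lies in the tangent cone. The same argument over $\K$, applied to the $\chi$ that are bounded below on $\cP$, proves the last assertion.

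Conversely, let $\nu$ be a lattice point of the tangent cone, and put $y=(1,\nu(t))\in(N\times A)(\kappa((t)))$. By Lemmas \ref{lem:gauss} and \ref{lem:poly}, the function $g\mapsto\bar f_\chi(gy)/\bar f_\chi(y)$ has coefficients in $\kappa[[t]]$, and its value at $1$ is $1$. So the invariant valuation $h\mapsto\operatorname{ord}_th(gy)$, with $g$ generic, equals $\nu$ on $\Lambda$.
\end{proof}

\begin{prop}\label{prop:cone}
$\cP=\cC$.
\end{prop}
\begin{proof}
Step 1. $\cP$ is a translate of $\cC$.

Apply Lemma \ref{lem:Xz} and Theorem \ref{thm:knop} at an interior point of a face of codimension two. If $p=2$ then $d$ is odd, so type $(2a)$ does not occur. Hence the inner normals of adjacent facets have non-positive scalar product.

We now use a classical argument on acute-angled polyhedra. A facet is cut out of its hyperplane by the inequalities of the adjacent facets. So the orthogonal projection of $\cP$ to this hyperplane lands in the facet. Projecting an interior point of any other facet, we see that \emph{all} pairs of distinct normals have non-positive product. The normals lie in an open half-space, so they are linearly independent. Thus $\cP=z_0+\cC$ for some $z_0$, and $-z_0\in\cC$.

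Step 2. $z_0$ lies in $\cC_0:=\cC\cap(-\cC)$.

Suppose not. Choose a cocharacter $\nu$ of $T$ that maps to a positive multiple of $-z_0$. Put
$$V'=\textstyle\bigoplus_jV_{\chi_j},\qquad\Phi=(\phi_{\chi_j})_j:X\to V',\qquad v=(v_j)=\Phi(x_1)\in V'(\cO).$$
By Lemma \ref{lem:gauss}, the non-zero coordinates of $\chi_j(t)^{-1}tv_j$ are monomials $b\tau(t)$ in $\cR(\cP)$. So $\tau$ vanishes on $\cC_0$ and $\langle\tau,\nu\rangle\ge0$. If $\langle\tau,\nu\rangle>0$, then $\val b\ge-\tau(z_0)>0$. Hence the limit
$$v'=\lim_{t\to0}\big(\chi_j(\nu(t))^{-1}\nu(t)v_j\big)_j$$
exists and has the same reduction $\bar v$ as $v$. It is a limit of vectors fixed by conjugates of $H$, so $\dim Gv'\le\dim X_\K$.

We claim that $Gv'$ is closed and has dimension $\dim X_\K$. The algebra $\kappa[X]$ is integral over the subalgebra generated by the translates of $\kappa[X]^U$, by \cite[Theorem 5]{Gr}. So $\Phi_\kappa$ is finite, and $G\bar v$ is closed of dimension $\dim X_\K$.

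Let $Y$ be the closed orbit in $\overline{Gv'}$. Work over a finite extension of $\Z_p$ over which $v'$ and $Y$ are defined, and let $\overline Y$ be the flat closure of $Y$ in $V'$. If $\overline Y$ missed $G\bar v$, power reductivity would give an integral invariant polynomial that vanishes on $Y$ and equals $1$ at $\bar v$. This is impossible, because an invariant takes the same value on $Y$ and at $v'$. So $\overline Y\supset G\bar v$, whence $\dim Y\ge\dim X_\K$. The claim follows.

By Luna's slice theorem \cite{Lu}, the stabilizer $H'$ of $v'$ contains a conjugate of $H_\K$. The dimensions agree, so this conjugate is the identity component of $H'$.

Let $T'<T$ be generated by the cocharacters that map to $\cC_0+\Q\nu$. It acts on each $v'_j\ne0$ through $\chi_j$. Hence it normalizes $H'$, and $T'\cap H'\subset T_0$. Therefore $\dim N_G(H)/H>\dim\cC_0$ over $\K$. But by \cite{BP}, $\dim N_G(H)/H$ is the dimension of the largest linear subspace of the valuation cone of $X_\K$. By Lemma \ref{lem:Xz} this subspace lies in $\cC_0$, a contradiction.
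\end{proof}

\begin{prop}\label{prop:comp}
If $p\nmid d$, then $X_{\Z_p}$ has a log homogeneous compactification.
\end{prop}
\begin{proof}
Step 1. The point $x_1$ can be chosen in $X^\circ(\Z_p)$.

By Lemma \ref{lem:poly}, $(X^\circ)^{T_0}$ is a torsor under the smooth connected group $N^{T_0}\rtimes A$. So it has a $\Z_p$-point $x_0$. Moving $x_1$ by $A(\cO)$, we may assume that $x_1\in N^{T_0}(\cO)x_0$.

Let $N'<N^{T_0}$ be generated by the root groups whose roots are non-negative on $\cC$. For $n\in N^{T_0}(\cO)$, the point $nx_1$ satisfies Lemma \ref{lem:poly} with the polyhedron $\cC$ exactly when $ana^{-1}\in N(\cO)$ for all $a$ with $\val a\in\cC$. Since $\cC$ is a cone, this means that $n\in N'(\cO)$. The set of these points is Galois stable. So it defines a $\Z_p$-point of the affine space $N'\bs N^{T_0}$, and this point lifts to $N^{T_0}(\Z_p)$.

We now have $X^\circ=N\times A$ over $\Z_p$. The integral closure of $\Z_p[\cA]$ in $\Q_p(X)$ is $\Z_p[N]\otimes\Z_p[\Lambda\cap\cC^\vee]$.

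Step 2. The construction.

By toric resolution, there is a finite set $\Xi\subset\Lambda$ such that the domains of linearity of $\min_{\chi\in\Xi}\chi$ on $\cC$ form a smooth fan $\Sigma$. Adding a multiple of $\lambda$, we may assume that $\Xi\subset\Gamma$. Let $\overline X$ be the normalization in $\Q_p(X)$ of the closure of the image of $X$ in
$$\bP(V_\lambda)\times\bP\big(\textstyle\bigoplus_{\chi\in\Xi}V_\chi\big).$$
It is projective, it carries a $G$-action, and it has a linearized ample line bundle.

Let $\overline X^\circ$ be the part lying over $\cA$. It is the normalized blow-up of $N\times\Spec\Z_p[\Lambda\cap\cC^\vee]$ along the fractional ideal generated by the coordinates of the $\phi_\chi$, $\chi\in\Xi$. By Lemma \ref{lem:gauss} this ideal is generated by the monomials $f_\chi$. Hence $\overline X^\circ=N\times A_\Sigma$, where $A_\Sigma$ is the smooth toric scheme of $\Sigma$.

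The preimage of $\overline X^\circ$ in $X$ is $N\times A$. Its complement in $\overline X^\circ$ is a relative simple normal crossing divisor. The logarithmic tangent bundle of $\overline X^\circ$ is generated by $\fr n+\fr t$, because $T\to A$ is smooth when $p\nmid d$.

The translates of $\overline X^\circ$ cover $\overline X$, and each boundary component is $G$-stable because $G$ has connected fibres. So $X\to\overline X$ is an open immersion, and the required properties hold everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}\label{ss:pfB}

Step 1. The last assertion, and $(1)\Rightarrow(4)$.

Fix one prime not dividing $d$. The construction in Proposition \ref{prop:comp} makes sense over $\Q$ with the same set $\Xi$, and yields a log homogeneous compactification of $X_\Q$. It spreads out to $\Z[1/m]$ for some $m$. For the finitely many primes that divide $m$ but not $d$, use Proposition \ref{prop:comp} itself. So Proposition \ref{prop:jets} holds with a single constant $c$ for all residue characteristics not dividing $d$.

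Enlarge $c$ so that it also serves for the pair $(G\times G,\Delta G)$, which has $d=1$. For this pair we obtain a linear isomorphism $\cH_\ell(F)\to\cH_\ell(E)$ that preserves the unit and commutes with left multiplication by the generators. It is therefore Kazhdan's isomorphism, and $\cM_\ell(F)\to\cM_\ell(E)$ is an isomorphism of modules over it.

Step 2. $(4)\Rightarrow(3)$.

Take $E$ of characteristic $0$. The group $B$ has finitely many geometric orbits on $X_E$, and each of them contains finitely many $B(E)$-orbits of rational points. So $(G,H)$ is $E$-spherical, and Theorem \ref{thm:A} applies.

Step 3. $(3)\Rightarrow(2)$.

Put $B^1=T(O_F)U(F)$ and $W=\Sc(G(F)/H(F))$. By Bernstein's form of Jacquet's lemma \cite{Bu}, $W^{K_1}$ maps onto the coinvariants $W_{B^1}$. The subrepresentation generated by $W^{K_1}$ is finitely generated over $G(F)$, and hence over $B(F)$. So $W_{B^1}$ is a Noetherian $\C[X_*(T)]$-module.

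The group $B^1$ is a union of compact subgroups. So taking coinvariants is exact, and $\Sc(Y)_{B^1}\ne0$ for every non-empty locally closed stable set $Y$. It follows that $B(F)\bs G(F)/H(F)$ is a Noetherian topological space. By \cite[6.8, 6.15]{BZ}, each of its non-empty closed subsets has a non-empty open Hausdorff subset, which must be finite. By Noetherian induction the whole space is finite.

Step 4. $(2)\Rightarrow(1)$.

Suppose that $p\mid d$. By Lang's theorem $G(\Z_p)$ acts transitively on $X(\Z_p)$, so we may assume that the base point lies in $X^\circ(\Z_p)$. Then $S=B\cap H$ is flat over $\Z_p$, since $B\to X^\circ$ is flat on both fibres.

By Lemma \ref{lem:finite}(1), the map $S\to B/N$ is finite. On the generic fibre it is an isomorphism onto $(U\cap M_Q)T_0$. Let $S_1$ be the closure of the identity component of the generic fibre of $S$. It is finite and birational over the smooth scheme $(U\cap M_Q)T_0^0$, where $T_0^0$ is the maximal subtorus of $T_0$. So it is isomorphic to that scheme. Thus $S_1$ is smooth with connected fibres, and $C=S/S_1$ is a finite flat group scheme with generic fibre $T_0/T_0^0$.

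Over $F$, the quotient $Y=H/S$ is open in $G/B$, and $H/S_1\to Y$ is a $C$-torsor. This gives an $H(F)$-invariant map $Y(F)\to H^1(F,C)$. It suffices to show that its image is infinite.

Suppose first that $C_{\F_p}$ is not \'etale. Each fibre of our map is the image of $Y'(F)$, for a twist $Y'$ of $H/S_1$. The variety $Y'$ is smooth, it has the same dimension as $Y$, and $Y'\to Y$ is nowhere \'etale. So each fibre has measure zero, and there must be infinitely many.

Suppose now that $C$ is \'etale. Then $\mu_p\subset C_{\Q_p}$ is unramified, so $p=2$ and $C$ contains the constant group $\Z/2$. By Lang's theorem its generator lifts to an element $s\in S(\F_2)$, which we may take to have order a power of $2$. By Sylow's theorem, $s$ lies in the unipotent radical of a Borel subgroup of $H_{\F_2}$. So $H^1(F,\langle s\rangle)\to H^1(F,H)$ is trivial, and every class in the image of $H^1(F,\langle s\rangle)\to H^1(F,C)$ comes from $Y(F)$.

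Since $F$ has characteristic $2$, the group $H^1(F,\langle s\rangle)$ maps onto $H^1(F,\Z/2)$, and the latter is infinite. The map $H^1(F,\Z/2)\to H^1(F,C)$ has finite kernel. So the image is infinite in this case too. \qed

\section{Applications}\label{sec:app}

\subsection{Transfer of multiplicities}

\begin{proof}[Proof of Corollary \ref{cor:C}]
For $\ell\ge1$, the representations generated by their $K_\ell$-fixed vectors form a direct factor of the category of smooth representations, equivalent to the category of $\cH_\ell$-modules \cite[3.9]{BD}. As $H(F)$ is unimodular, for irreducible $\rho$ with $\rho^{K_\ell}\ne0$ we get
$$\Hom_{H(F)}(\rho,\C)\cong\Hom_{G(F)}(\Sc(G(F)/H(F)),\widetilde\rho)\cong\Hom_{\cH_\ell(F)}(\cM_\ell(F),\widetilde\rho^{K_\ell}).$$
Choose $E$ of characteristic $0$ that is $(\ell+c)$-close to $F$. By Theorem \ref{thm:B}, the right side is isomorphic to $\Hom_{H(E)}(\rho',\C)$ for an irreducible representation $\rho'$ of $G(E)$. This space is finite-dimensional by Theorem \ref{thm:A}.
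\end{proof}

\subsection{Examples}

Suppose that $(G,H)_\C$ is a symmetric pair with involution $\theta$. For a suitable choice of $B$ and $T$, the lattice $\Lambda$ lies in the $(-1)$-eigenspace of $\theta$ and contains all the characters $\chi-\theta\chi$. So the torsion of $X^*(T)/\Lambda$ is killed by $2$, and $d$ is a power of $2$.

\begin{proof}[Proof of Theorem \ref{thm:D}]
For $(\GL_{n+k},\GL_n\times\GL_k)$, the lattice $\Lambda$ is spanned by the characters $\epsilon_i-\epsilon_{n+k+1-i}$ with $i\le\min(n,k)$. It is saturated, so $d=1$.

The strong Gelfand property of $(\SO_{n+1},\SO_n)$ is the Gelfand property of $(\SO_{n+1}\times\SO_n,\Delta\SO_n)$. For this pair $\Gamma$ is given by the interlacing inequalities of the classical branching rule. Their solutions generate $X^*(T)$, so again $d=1$.

In characteristic zero the two statements are proved in \cite{JR} and \cite{Wa}. Corollary \ref{cor:C} gives them in every positive characteristic.
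\end{proof}

\end{document}
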